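\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}

\begin{document}

\title{On the Lifshitz--Slyozov law\\ for the Ising chain with Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the growth of domains in the one-dimensional Ising model with spin-exchange dynamics after a quench to a low temperature $1/\beta$. The mean domain length at time $t$ is predicted to be of order $(e^{-4\beta}t)^{1/3}$ until it reaches the equilibrium correlation length $\xi=e^{2\beta}$. First we prove this law, with constants independent of the temperature, for lengths between a fixed power of $\beta$ and $\xi$. Both bounds hold at every time for lengths up to $\xi^{1-\delta}$; beyond that, one of them is obtained on time average. In particular, the density of domain walls reaches its equilibrium order at a time of order $\xi^5$. Then we prove the law at all times for the zero-temperature model in which every domain diffuses at a rate inversely proportional to its length.
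\end{abstract}

\section{Introduction}

This paper concerns the coarsening of the Ising chain under the dynamics of Kawasaki~\cite{Kawasaki}, which exchanges neighboring spins and so conserves the magnetization. In conservative systems the size of domains is expected to grow like $t^{1/3}$; this is the Lifshitz--Slyozov law~\cite{LS,Bray}. The mechanism on the line was identified in~\cite{CST,CKS}. A spin that leaves its domain crosses the next one, of length $\ell$, with probability about $1/\ell$, and the crossing shifts that domain by one site. Hence domains diffuse at a rate inversely proportional to their length. The resulting growth law is supported by simulations and closure approximations~\cite{CKS,MHL,BK}. To our knowledge it has not been proved, either for the spin system or for the simplified system of diffusing domains.

For $\sigma\in\{-1,1\}^{\Z}$ put $n_x=\I_{\{\sigma_x\neq\sigma_{x+1}\}}$. If $n_x=1$, the bond $x=\{x,x+1\}$ carries a \emph{wall}. A \emph{domain} is a maximal interval of equal spins. Let
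$$
\xi=e^{2\beta},\qquad \eps=e^{-4\beta}=\xi^{-2},\qquad \gamma_1,\gamma_2\in[1/2,1].
$$
The spins at $x$ and $x+1$ are exchanged at rate
\begin{equation}\label{f_rates}
w_x(\sigma)=n_x\cdot\begin{cases}
\eps\gamma_2,& n_{x-1}+n_{x+1}=0\quad\mbox{(emission)},\\
\gamma_1,& n_{x-1}+n_{x+1}=1\quad\mbox{(hop)},\\
\gamma_2,& n_{x-1}+n_{x+1}=2\quad\mbox{(absorption)}.
\end{cases}
\end{equation}
These moves change the number of walls by $2$, $0$ and $-2$. The choice $\gamma_1=\gamma_2=1$ gives the Metropolis rates, and $\gamma_1=\frac12$, $\gamma_2=\frac1{1+\eps}$ gives the heat-bath rates. The dynamics is reversible for the Ising measure at inverse temperature $\beta$, under which walls have density $1/(1+\xi)$.

We start from independent spins with mean $m\in(-1,1)$ and study the density of walls
$$
\rho(t)=\p\{\sigma_0(t)\neq\sigma_1(t)\},
$$
that is, the inverse of the mean domain length. Our first main result is the following.

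\begin{thm}\label{thm_main}
There exist $c,C,\beta_0>0$, depending only on $m$, such that for all $\beta\geq\beta_0$ and all $t$ with $\beta^{75}\leq\eps t\leq\xi^3$
\begin{enumerate}
\item[(i)] $\rho(t)\geq c\,(\eps t)^{-1/3}$;
\item[(ii)] $\frac2t\int_{t/2}^t\rho(s)ds\leq C(\eps t)^{-1/3}$;
\item[(iii)] $\rho(t)\leq C\delta^{-1}(\eps t)^{-1/3}$, if $\delta\in(0,1)$ and $\eps t\leq\xi^{3(1-\delta)}$.
\end{enumerate}
\end{thm}

For example, $\rho(e^{a\beta})$ is of exact order $e^{-(a-4)\beta/3}$ as $\beta\to\infty$, for every $a\in(4,10)$. The theorem also gives the dynamical exponent $z=5$ of~\cite{CST,Zwerger}, in the following sense.

\begin{cor}\label{cor_z}
There exist $c,K_0>0$, depending only on $m$, such that for each $K\geq K_0$ and all large $\beta$
$$
(c/K)^3\,\xi^5\leq\inf\{t:\ \rho(t)\leq K/\xi\}\leq\xi^5.
$$
\end{cor}

Our second main result concerns the \emph{system of diffusing domains}, which is used in the physics literature to describe the zero-temperature limit on the time scale $1/\eps$~\cite{MHL,BK}. Here each finite domain $I$ is shifted by one site to the left, and to the right, at rate $1/|I|$. A shift exchanges the opposite spin at one end of $I$ with the spin of $I$ at the other end. We allow any process with translation invariant law that solves the corresponding martingale problem on local functions. Such processes exist: the generator maps local functions to continuous ones, so one can take a limit point of the systems on rings.

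\begin{thm}\label{thm_domains}
For the system of diffusing domains started from independent spins with mean $m\in(-1,1)$, there exist $c,C>0$, depending only on $m$, such that
$$
c\,(1+t)^{-1/3}\leq\rho(t)\leq C(1+t)^{-1/3},\quad t\geq0.
$$
\end{thm}

\begin{rem}
For the spin system we do not obtain sharp bounds in the initial window $1\ll\eps t<\beta^{75}$, and the exponent $75$ is not optimized. When $\eps t=\xi^{3-o(1)}$, our sharp upper bound on $\rho$ is the averaged one. We do not prove that $(\eps t)^{1/3}\rho(t)$ converges.
\end{rem}

For the non-conservative dynamics of Glauber~\cite{Glauber}, the two-point function solves a closed linear equation, from which the growth law $t^{1/2}$ can be read off. No such equation is available for~\eqref{f_rates}. The relaxation estimates of Lu and Yau~\cite{LuYau} apply to the chain at each fixed temperature, but they do not track the dependence on $\beta$. The method of Kohn and Otto~\cite{KO} shows, on time average, that Cahn--Hilliard dynamics cannot coarsen faster than $t^{1/3}$; it does not show that coarsening takes place. Two-sided laws are known for irreversible aggregation, where a cluster keeps its mass until it merges: see Konarovskyi~\cite{Kon1,Kon2} and Berger, Procaccia and Sharon~\cite{BPS}. In our systems the lengths of all domains fluctuate, and in the spin system new domains are also created.

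The main idea is taken from the work of Konarovskyi~\cite{Kon2} on the modified Arratia flow $X$, a system of coalescing particles with diffusion rates inversely proportional to their masses. By~\cite[Proposition~6.2]{Kon2}, $\E\|X(t)-X(0)\|_{L_2}^2$ is the time integral of the expected number of particles. Thus every particle makes the same contribution, whatever its mass. The same is true here for the height function, whose increments are the spins: a shift of a domain of length $\ell$ changes the height by $2$ at $\ell$ sites and occurs at rate $1/\ell$. Cutting off the squared norm of the height at a scale $L$ leads to the weighted correlation
\begin{equation}\label{f_G}
G_L(t)=\kappa\sum_{y\in\Z}\theta^{|y|}\,\E\,\sigma_0(t)\sigma_y(t),\qquad \theta=e^{-1/L},\quad\kappa=\frac{1-\theta}{1+\theta}.
\end{equation}
It is bounded, and for diffusing domains it grows at a rate of order $L^{-2}\rho$ as long as $\rho\geq3/L$. Both halves of Theorem~\ref{thm_domains} come from this observation.

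To pass to the spin system we add to $G_L$ an explicit corrector for the isolated spins that travel across domains, and bound the remainder by the entropy production. This scheme follows the entropy method of Guo, Papanicolaou and Varadhan~\cite{GPV} and Varadhan's method for non-gradient systems (see~\cite{KL}). The free energy contains a factor $\beta$, so entropy bounds alone would lose powers of $\beta$. The corrector makes the remainder small enough to absorb this loss.

\subsection{Organization of the article}

Section~\ref{s_def} contains the notation and the entropy inequalities. In Section~\ref{s_domains} we compute the effect of a shift on $G_L$ and prove Theorem~\ref{thm_domains}. The densities of isolated spins are estimated in Section~\ref{s_mono}. Section~\ref{s_corr} is the core of the paper: it constructs the corrector and gives a two-sided differential inequality for the spin system. Theorem~\ref{thm_main} and Corollary~\ref{cor_z} are derived in Section~\ref{s_proofs}. The standard proof of the free energy inequality is placed in the appendix.

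\section{Basic definitions}\label{s_def}

\subsection{Notation}

Let $\mu_t$ be the law of $\sigma(t)$, and let $\mu_t[f]$ denote the integral of $f$. We often omit $t$. The law $\mu$ is translation invariant, so almost surely either there are no walls or all domains are finite. We consider only such configurations. Unless stated otherwise, $c,C$ are positive absolute constants that may change from line to line.

The \emph{density} of domains with a given property is the probability that such a domain has its left end at $0$. The density of all domains is $\rho$. Since domains are disjoint,
\begin{equation}\label{f_length}
\mu\big[\,|I|;\ \mbox{a domain $I$ starts at }0\,\big]\leq1.
\end{equation}
In particular, domains longer than $k$ have density at most $1/k$.

Let $\sigma^x$ be obtained from $\sigma$ by exchanging the spins at $x$ and $x+1$. Let $f_0$ be a continuous function whose oscillations under single spin flips are summable, and let $f_x$ be its translates. The formal sum $\F=\sum_xf_x$ has well-defined increments under changes of finitely many spins, and we write $\nabla\F(\sigma)=\F(\sigma^0)-\F(\sigma)$. Such an $f_0$ is in the domain of the generator of the spin system~\cite[Chapter~I]{Liggett}. By translation invariance,
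\begin{equation}\label{f_derivative}
\frac{d}{dt}\mu_t[f_0]=\mu_t[w_0\nabla\F].
\end{equation}

\subsection{Entropy production}

Let $Q_x(d\sigma)=w_x(\sigma)\mu(d\sigma)$, and let $Q_x'$ be the image of $Q_x$ under $\sigma\mapsto\sigma^x$. Define the measure
$$
dH_x=\Big(\sqrt{dQ_x}-\sqrt{dQ_x'}\Big)^2
$$
by means of densities with respect to $Q_x+Q'_x$. Its total mass $D=D(t)$ is the squared Hellinger distance between $Q_x$ and $Q_x'$, and it does not depend on $x$.

If $u$ is bounded and $u(\sigma^0)=-u(\sigma)$, then $2\mu[w_0u]=\int u\,d(Q_0-Q_0')$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{f_CS}
|\mu[w_0u]|\leq\sqrt{D\,\mu[w_0u^2]}.
\end{equation}
For an event $E$ and its image $E^x$ under the exchange, the triangle inequality in $L_2$ gives
\begin{equation}\label{f_triangle}
\sqrt{Q_x(E)}\leq\sqrt{Q_x(E^x)}+\sqrt{H_x(E)}.
\end{equation}

\begin{prp}\label{prp_entropy}
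For the spin system and all $0\leq s\leq t$
\begin{equation}\label{f_entropy}
\rho(t)\log\frac{\xi\rho(t)}{e}+2\int_s^tD(r)dr\leq2\beta\rho(s).
\end{equation}
\end{prp}

The proof is given in Appendix~\ref{s_app}. Since $x\log(\xi x/e)\geq-1/\xi$, the proposition implies
\begin{equation}\label{f_budget}
\int_s^{\infty}D(r)dr\leq\beta\rho(s)+1/\xi.
\end{equation}

\section{A system of diffusing domains}\label{s_domains}

Fix $L\geq2$, and let $\theta,\kappa$ be as in~\eqref{f_G}. Then $\kappa\sum_y\theta^{|y|}=1$, and both $\kappa$ and $1-\theta$ are of order $1/L$. Put
$$
g_x=\kappa\sum_y\theta^{|x-y|}\sigma_x\sigma_y,\qquad\G=\sum_xg_x,\qquad\omega(\ell)=\frac{1-\theta^{\ell}}{\ell},
$$
so that $G_L=\mu[g_0]$. The function $\omega$ decreases and $\omega(\ell)\leq\min\{1/L,1/\ell\}$. We have $\mu\{\sigma_0\neq\sigma_y\}\leq|y|\rho$ and $\kappa\sum_y|y|\theta^{|y|}=1/\sinh(1/L)\leq L$. Therefore
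\begin{equation}\label{f_G_bounds}
|G_L|\leq1,\qquad G_L\geq1-2L\rho,\qquad G_L(0)=m^2+(1-m^2)\kappa\leq m^2+\frac1L.
\end{equation}

For a sign $\vs$ define
$$
A_a=8\kappa\sum_{y<a}\theta^{a-y}\I_{\{\sigma_y\neq\vs\}},\qquad B_b=8\kappa\sum_{y>b}\theta^{y-b}\I_{\{\sigma_y\neq\vs\}}.
$$
Both take values in $[0,4]$. Flipping a spin at $x$ from $\vs$ to $-\vs$ changes $\G$ by
$$
-4(1-\kappa)+8\kappa\sum_{y\neq x}\theta^{|x-y|}\I_{\{\sigma_y\neq\vs\}}.
$$
Fix the spins outside an interval $[a,b]$. For $x\in[a,b]$, let $\sigma^{(x)}$ have the spin $-\vs$ at $x$ and the spin $\vs$ at all other sites of $[a,b]$. Then, up to a term that does not depend on $x$,
\begin{equation}\label{f_profile}
\G(\sigma^{(x)})=A_a\theta^{x-a}+B_b\theta^{b-x}.
\end{equation}
Taking $[a,b]=[0,1]$, we see in particular that $|\nabla\G|\leq4/L$.

For a domain $I$, let $\Delta^+(I)$ and $\Delta^-(I)$ be the changes of $\G$ under its right and left shift, and set
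$$
\Gamma(I)=\frac{\Delta^+(I)+\Delta^-(I)}{|I|}.
$$

\begin{lem}\label{lem_shift}
Every domain $I$ satisfies $|\Delta^{\pm}(I)|\leq4|I|/L$ and $0\leq\Gamma(I)\leq C/L^2$. If $I,I'$ are adjacent domains of lengths at most $L$, then $\Gamma(I)+\Gamma(I')\geq c/L^2$.
\end{lem}

\begin{proof}
Let $I=[a,b]$ have sign $\vs$ and length $\ell$. Formula~\eqref{f_profile}, applied to $[a,b+1]$ and $[a-1,b]$, gives
$$
\Delta^+(I)=(1-\theta^{\ell})(A_a-B_{b+1}),\qquad\Delta^-(I)=(1-\theta^{\ell})(B_b-A_{a-1}).
$$
This proves the first bound. Since $\sigma_{a-1}=-\vs$, we have $A_a=\theta(8\kappa+A_{a-1})$. Hence
$$
A_a-A_{a-1}=8\kappa(1-\theta)\sum_{y<a-1}\theta^{a-1-y}\I_{\{\sigma_y=\vs\}},
$$
and the symmetric formula holds for $B_b-B_{b+1}$. Thus
$$
\Gamma(I)=8\kappa(1-\theta)\omega(\ell)\Big(\sum_{y<a-1}\theta^{a-1-y}\I_{\{\sigma_y=\vs\}}+\sum_{y>b+1}\theta^{y-b-1}\I_{\{\sigma_y=\vs\}}\Big),
$$
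which lies in $[0,C/L^2]$.

Now let $I'=[b+1,b']$, and let both lengths be at most $L$. Then $\omega(|I|),\omega(|I'|)\geq c/L$. Every site $y>b'+1$ has the sign of $I$ or the sign of $I'$, and $\theta^{y-b-1}\geq e^{-1}\theta^{y-b'-1}$. So $\Gamma(I)+\Gamma(I')\geq cL^{-3}\sum_{k\geq1}\theta^k\geq cL^{-2}$.
\end{proof}

Each domain belongs to two pairs of adjacent domains. By~\eqref{f_length},
\begin{equation}\label{f_pairs}
\mbox{adjacent pairs with both lengths at most $L$ have density at least }\rho-\frac2L.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_domains}]
A shift never increases the number of walls, so $\rho$ is non-increasing. By translation invariance, $G_L'=\mu[\Gamma(I);\ \mbox{a domain $I$ starts at }0]$. Lemma~\ref{lem_shift} and~\eqref{f_pairs} yield
$$
\frac{c}{L^2}\Big(\rho-\frac2L\Big)\leq G_L'\leq\frac{C\rho}{L^2}.
$$
Integrating the left inequality and using $|G_L|\leq1$, we get $\rho(t)\leq2/L+CL^2/t$. The choice $L=t^{1/3}$ proves the upper bound for $t\geq8$, and for $t<8$ it is trivial.

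We insert the upper bound into the right inequality and use~\eqref{f_G_bounds}:
$$
1-2L\rho(t)\leq G_L(t)\leq m^2+\frac1L+\frac{Ct^{2/3}}{L^2}.
$$
Taking $L=K(1+t)^{1/3}$ with $K=K(m)$ large gives $\rho(t)\geq(1-m^2)/(4L)$.
\end{proof}

\section{Estimations of the densities of isolated spins}\label{s_mono}

From now on we consider the spin system. A \emph{monomer} is a domain of length one. Its \emph{neighbors} are the two adjacent domains, and we denote their lengths by $l$ (left) and $r$ (right). A hop moves a monomer by one site and changes $(l,r)$ to $(l\pm1,r\mp1)$. For an integer $k\geq1$ let
\begin{itemize}
\item $p(k)$ be the density of monomers with $\min\{l,r\}\leq k$;
\item $q(k)$ be the density of monomers with a neighbor that has length at most $k$ and borders another monomer.
\end{itemize}
We estimate both by carrying a monomer to the far end of a neighbor, where it is absorbed.

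\begin{lem}\label{lem_move}
Let $E$ be an event on which $\{0\}$ is a monomer with $l\leq k$. Let $\widehat E$ be the image of $E$ under the exchange of the spins at $0$ and $-l$. Then
$$
\mu(E)\leq2\eps\mu(\widehat E)+4k^2D.
$$
The mirror statement holds for the right neighbor.
\end{lem}

\begin{proof}
Let $E_{l,0}$ be the part of $E$ on which the left neighbor has length $l$. For $1\leq i\leq l$, let $E_{l,i}$ be the image of $E_{l,i-1}$ under the exchange at the bond $-i$. For $i<l$ this exchange and its inverse are hops. For $i=l$ it is an absorption and its inverse is an emission. Since $\gamma_1,\gamma_2\geq\frac12$, repeated use of~\eqref{f_triangle} gives
$$
\sqrt{\mu(E_{l,0})}\leq\sqrt{\eps\mu(E_{l,l})}+\sum_{i=1}^l\sqrt{2H_{-i}(E_{l,i-1})}.
$$
Hence
$$
\mu(E_{l,0})\leq2\eps\mu(E_{l,l})+4k\sum_{i=1}^lH_{-i}(E_{l,i-1}).
$$
On $E_{l,l}$ the domain containing $0$ starts at $1-l$, so these events are disjoint, and their union is $\widehat E$. For fixed $i$ the events $E_{l,i-1}$, $l\geq i$, are also disjoint, so their $H_{-i}$-measures add up to at most $D$. It remains to sum over $l\leq k$.
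\end{proof}

\begin{prp}\label{prp_pq}
For all $k\geq1$
\begin{equation}\label{f_p}
p(k)\leq4\eps\min\{1,k\rho\}+8k^2D.
\end{equation}
If $k\leq k'$ and $\eps k\leq1$, then
\begin{equation}\label{f_q}
q(k)\leq C\Big(\frac{\eps k}{k'}+\eps^2k+k'^2D\Big).
\end{equation}
\end{prp}

\begin{proof}
On the event $\widehat E$ of Lemma~\ref{lem_move}, a domain starts at one of the sites $1-k,\ldots,0$. So $\mu(\widehat E)\leq\min\{1,k\rho\}$. This and the mirror statement give~\eqref{f_p}.

For~\eqref{f_q} it is enough, by symmetry of the argument, to consider the event that $\{0\}$ and $\{-l-1\}$ are monomers, where $l\leq k$. We split it according to the length $r$ of the right neighbor of $\{0\}$.

If $r>k'$, we move the monomer to the left. In the image, a domain longer than $k'$ starts at one of $k$ given sites. By~\eqref{f_length} the image has probability at most $k/k'$. This part therefore has probability at most $2\eps k/k'+4k^2D$.

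If $r\leq k'$, we move the monomer to the right. In the image, one of the $k$ sites $-k-1,\ldots,-2$ is a monomer whose right neighbor has length $l+r\leq2k'$. This part has probability at most $2\eps kp(2k')+4k'^2D$, and we apply~\eqref{f_p}.
\end{proof}

At early times $D$ is large, and we need a bound that does not involve it.

\begin{lem}\label{lem_early}
For all $k\geq1$ and $t\geq0$, $\int_0^tp(k)ds\leq Ck(1+\eps t)$.
\end{lem}

\begin{proof}
Let $\pi=\mu\{n_{-1}=n_0=n_1=1\}$. Then $p(1)\leq2\pi$ and $\rho'\leq2\gamma_2(\eps-\pi)$. Hence
\begin{equation}\label{f_p1}
\int_0^tp(1)ds\leq2(1+\eps t).
\end{equation}
Put $U(\ell)=\sum_{i=0}^{\ell-1}(k-i)_+$. Let $v_x=U(|I|)$ if a domain $I$ starts at $x$, and $v_x=0$ otherwise. The function $v_0$ is local, because $U$ is constant for $\ell\geq k$. Moreover $0\leq\mu[v_0]\leq k$ by~\eqref{f_length}, and any exchange changes $\sum_xv_x$ by at most $Ck$.

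The second difference of $U$ at $\ell\geq1$ is $-\I_{\{\ell\leq k\}}$. So the two hops of a monomer with $l,r\geq2$ contribute $-\gamma_1(\I_{\{l\leq k\}}+\I_{\{r\leq k\}})$ to the drift of $\sum_xv_x$. All other moves have total rate at most $C(p(1)+\eps)$ per site. By~\eqref{f_derivative},
$$
\frac{d}{dt}\mu[v_0]\leq-\frac12p(k)+Ck(p(1)+\eps).
$$
We integrate and use~\eqref{f_p1}.
\end{proof}

\section{Construction of the corrected functional}\label{s_corr}

In this section $\beta$ is larger than an absolute constant, and
\begin{equation}\label{f_range}
\beta^6\leq L\leq\xi^{3/2},\qquad R=\lceil\beta^2L\rceil.
\end{equation}
Then
\begin{equation}\label{f_small}
R\leq L^2,\qquad\eps(R+1)\leq\beta^{-2},\qquad\theta^{2R}\leq e^{-2\beta^2}\leq\eps\beta^{-2}L^{-2}.
\end{equation}

\subsection{The corrector}

While a monomer travels through a domain, $\G$ is the convex function~\eqref{f_profile} of its position. The corrector replaces this function by its chord, with a cutoff at the distance $R$. For $l,r\geq0$ set
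$$
\varphi(l,r)=\Big(1-\theta^l-l\,\omega\big((l+r)\wedge R\big)\Big)\I_{\{l\leq R\}}.
$$
This function is continuous, takes values in $[0,1]$, and vanishes if $l=0$ or $r=0$. Since $\ell|\omega'(\ell)|\leq\omega(\ell)\leq1/L$, it is Lipschitz with constant $C/L$. Therefore
\begin{equation}\label{f_phi}
0\leq\varphi(l,r)\leq C\min\{1,l/L,r/L\}.
\end{equation}

If $\{x\}$ is a monomer with neighbors of lengths $l,r$ and of sign $\vs$, we put
$$
\psi_x=A_{x-l}\,\varphi(l,r)+B_{x+r}\,\varphi(r,l).
$$
Otherwise $\psi_x=0$. The function $\psi_0$ depends on $l,r$ only through $l\wedge(R+1)$ and $r\wedge(R+1)$, so~\eqref{f_derivative} applies to it. Define
$$
\F=\G+\sum_x\psi_x,\qquad F_L(t)=\mu_t[g_0+\psi_0].
$$
By~\eqref{f_phi} and~\eqref{f_length},
\begin{equation}\label{f_FG}
0\leq F_L-G_L\leq C/L.
\end{equation}

\subsection{The flow along channels}

A \emph{channel} consists of an interval $[a,b]$ with $2\leq b-a\leq R$, a sign $\vs$, and fixed spins outside $[a,b]$ such that $\sigma_{a-1}=\sigma_{b+1}=-\vs$. Its states are the configurations $\sigma^{(a)},\ldots,\sigma^{(b)}$ from~\eqref{f_profile}. Consecutive states differ by one exchange. The moves out of the two end states are emissions, their inverses are absorptions, and all other moves are hops. Passing through the whole channel shifts a domain of length $b-a$.

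Let
$$
\nu=\frac{\G(\sigma^{(b)})-\G(\sigma^{(a)})}{b-a}=(B_b-A_a)\,\omega(b-a).
$$
We assign to the move $\sigma^{(x)}\to\sigma^{(x+1)}$ the value $\nu$ if it is a hop, and the value $\nu\gamma_1/\gamma_2$ if $x=a$ or $x=b-1$. The inverse move gets the opposite value. Let $j(\sigma)$ be the sum of the values assigned to the move $\sigma\to\sigma^0$ by all channels.

A move and the sign $\vs$ determine the channel. So a move belongs to at most two channels. A hop belongs to at most one, namely the channel in which the hopping monomer travels, because the other sign would give $b-a=1$. Hence $|j|\leq C/L$, and $j(\sigma^0)=-j(\sigma)$.

\begin{lem}\label{lem_flow}
We have
$$
\frac{c\eps}{L^2}\Big(\rho-\frac2L\Big)-\frac{C\eps p(R)}{L}\leq\mu[w_0j]\leq\frac{C\eps\rho}{L^2}+\frac{C\eps p(R)}{L}.
$$
\end{lem}

\begin{proof}
By translation invariance we may group the terms of $\mu[w_0j]$ by channels. For a state of a channel, we add up the products of rate and value over the moves of this channel that leave the state. At an inner state the result is $\gamma_1\nu-\gamma_1\nu=0$. At $\sigma^{(a)}$ it is $\eps\gamma_1\nu$, and at $\sigma^{(b)}$ it is $-\eps\gamma_1\nu$.

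The state $\sigma^{(a)}$ contains the domain $I=[a+1,b]$, whose left neighbor is not a monomer, and $\nu=\Delta^-(I)/|I|$. Conversely, each domain with $2\leq|I|\leq R$ whose left neighbor is not a monomer arises in this way from exactly one channel. The same holds for $\sigma^{(b)}$, right neighbors and $\Delta^+$.

Domains of length at most $R$ that border a monomer have density at most $2p(R)$. By Lemma~\ref{lem_shift} we obtain
$$
|\mu[w_0j]-\eps\gamma_1M|\leq\frac{C\eps p(R)}{L},
$$
where
$$
M=\mu[\Gamma(I);\ \mbox{a domain $I$ with $2\leq|I|\leq R$ starts at }0].
$$
The same lemma gives $0\leq M\leq C\rho/L^2$. Among the pairs in~\eqref{f_pairs}, those containing a monomer have density at most $2p(R)$. So $M\geq cL^{-2}(\rho-2/L-2p(R))$.
\end{proof}

\subsection{Estimation of the remainder}

We now show that $u=\nabla\F-j$ is small for most moves.

\begin{lem}\label{lem_u}
The following bounds hold.
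\begin{enumerate}
\item[(a)] $|u|\leq C/L$.
\item[(b)] Suppose that the exchange at the bond $0$ is a hop of a monomer with $l,r\geq3$, and that no neighbor of length at most $R+1$ borders another monomer. Then $|u|\leq C/R$.
\item[(c)] If the exchange is a hop of a monomer with $l,r>R+1$, then $|u|\leq C\theta^R$ and $|\nabla\G|\leq C\theta^R$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $n_0=1$. The exchange keeps the wall at the bond $0$, switches $n_{-1}$ and $n_1$, and changes no other $n_x$. We examine the increments of the terms $\psi_x$.

\emph{Sites $x\geq3$.} Such a site is a monomer either in both of $\sigma,\sigma^0$ or in neither. Suppose it is one, and let $[a,x-1]$ be its left neighbor. Its right neighbor and the factor $B$ in $\psi_x$ do not change.

If $a\geq3$, then $a$ does not change either, and $A_a$ changes by at most $CL^{-2}\theta^a$. By~\eqref{f_phi}, the factor multiplying $A_a$ is at most
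$$
C\min\Big\{1,\frac{x-a}{L}\Big\}\leq\frac CL\sum_{y=a}^{x-1}\theta^{y-a}.
$$
The left neighbors of different monomers are disjoint. So the total change of all these terms is at most
\begin{equation}\label{f_far}
CL^{-3}\sum_{y\geq a_*}\theta^y\leq CL^{-2}\theta^{a_*},
\end{equation}
where $a_*$ is the smallest of these values of $a$.

Otherwise $a$ switches between $1$ and $2$. This happens for at most one $x$, which we call exceptional. The length of its left neighbor changes by one, and $A_a$ changes by at most $C/L$. Hence $\psi_x$ changes by at most $C/L$. If $x\geq R+3$, the left neighbor is longer than $R$ in both configurations, and $\psi_x$ does not change.

The sites $x\leq-2$ are treated by reflection.

\emph{Sites $x\in\{-1,0,1,2\}$.} If the move is an emission or an absorption, each monomer at these sites, before or after the move, has a neighbor of length one. Then $\psi_x\leq C/L$ by~\eqref{f_phi}. Since $|\nabla\G|,|j|\leq C/L$, this proves (a) for such moves.

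Now let the move be a hop. By reflection we may assume that the monomer goes from $0$ to $1$. The site $-1$ can be a monomer only before the hop, and only if $l=1$. The site $2$ can be a monomer only after the hop, and only if $r=2$. In both cases it has a neighbor of length one. So these two sites contribute at most $C/L$, and they contribute nothing if $l,r\geq3$.

For the hopping monomer, the interval $[a,b]=[-l,r]$ and the factors $A_a,B_b$ do not change. By~\eqref{f_profile}, the quantity
$$
Z=\nabla\G+\psi_1(\sigma^0)-\psi_0(\sigma)
$$
is the increment of
$$
A_a\big(\theta^l+\varphi(l,r)\big)+B_b\big(\theta^r+\varphi(r,l)\big)
$$
when $(l,r)$ is replaced by $(l+1,r-1)$. If $l+r\leq R$, then $Z=(B_b-A_a)\omega(l+r)=j$. If $l+r>R$, then $j=0$. In that case $\theta^l+\varphi(l,r)$ equals $1-l\omega(R)$ for $l\leq R$ and $\theta^l$ for $l\geq R$, so $|Z|\leq8\omega(R)\leq8/R$. This completes the proof of (a).

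Under the assumptions of (b), the exceptional sites and the sites $-1,2$ contribute nothing. Hence $|u|\leq8/R+CL^{-2}\leq C/R$, by~\eqref{f_far} and~\eqref{f_small}.

In case (c) the assumptions of (b) hold. In addition, $Z=\nabla\G$ is at most $C\theta^R$ in absolute value, and $a_*>r>R$ in~\eqref{f_far}; likewise on the left.
\end{proof}

\begin{prp}\label{prp_main}
Under~\eqref{f_range}, for all $t\geq0$
\begin{equation}\label{f_main}
\frac{c\eps}{L^2}\Big(\rho-\frac2L\Big)-C\mathcal{E}\leq F_L'\leq\frac{C\eps\rho}{L^2}+C\mathcal{E},
\end{equation}
where
$$
\mathcal{E}=\frac{\eps^2}{L}+\frac1L\sqrt{\eps(\rho+\beta^{-2})D}+\beta^4D.
$$
\end{prp}

\begin{proof}
By~\eqref{f_derivative}, $F_L'=\mu[w_0j]+\mu[w_0u]$. To the first term we apply Lemma~\ref{lem_flow}. By~\eqref{f_p} and $\eps L\leq1$, the error there satisfies
$$
\frac{\eps p(R)}{L}\leq C\Big(\frac{\eps^2}{L}+\beta^4D\Big).
$$

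We turn to the second term. Emissions at the bond $0$ have mean rate at most $\eps\rho$. An absorption involves a monomer with a neighbor of length one. Therefore Lemma~\ref{lem_u} gives
$$
\mu[w_0u^2]\leq C\left(\frac{\eps\rho+p(2)+q(R+1)}{L^2}+\frac{p(R+1)}{R^2}+\theta^{2R}\right).
$$
We use Proposition~\ref{prp_pq}, with $k=R+1$ and $k'=\lceil\beta^2k\rceil$ in~\eqref{f_q}. Together with~\eqref{f_small} it yields
$$
p(2)\leq C(\eps\rho+D),\qquad q(R+1)\leq C\big(\eps\beta^{-2}+\beta^8L^2D\big),
$$
$$
\frac{p(R+1)}{R^2}\leq C\Big(\frac{\eps}{\beta^4L^2}+D\Big).
$$
Thus
$$
\mu[w_0u^2]\leq C\left(\frac{\eps(\rho+\beta^{-2})}{L^2}+\beta^8D\right).
$$
Since $u(\sigma^0)=-u(\sigma)$, inequality~\eqref{f_CS} gives $|\mu[w_0u]|\leq C\mathcal{E}$.
\end{proof}

The initial stage of the evolution is covered by the following rougher bound.

\begin{lem}\label{lem_initial}
Under~\eqref{f_range}, for all $t\geq0$
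$$
|G_L(t)-G_L(0)|\leq C\sqrt{\beta^3(1+\eps t)/L}.
$$
\end{lem}

\begin{proof}
From $|\nabla\G|\leq4/L$, Lemma~\ref{lem_u}(c) and~\eqref{f_small} we get
$$
\mu[w_0(\nabla\G)^2]\leq CL^{-2}(\eps+p(R+1)).
$$
By Lemma~\ref{lem_early}, the integral of the right hand side over $[0,t]$ is at most $C\beta^2(1+\eps t)/L$. Also $\int_0^tD\,ds\leq2\beta$ by~\eqref{f_budget}. We conclude by~\eqref{f_derivative},~\eqref{f_CS} and the Cauchy--Schwarz inequality in time.
\end{proof}

\section{The growth law (proofs of Theorem~\ref{thm_main} and Corollary~\ref{cor_z})}\label{s_proofs}

Set
$$
\bar\rho(t)=\frac2t\int_{t/2}^t\rho(s)ds,\qquad\D(t)=\int_{t/2}^tD(s)ds,\qquad y(t)=(\eps t)^{1/3}\bar\rho(t).
$$

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We begin with (ii). Let $\beta^{18}\leq\eps t\leq\xi^3$ and $L=(\eps t)^{1/3}$. Then~\eqref{f_range} holds and $\eps L^2\leq1$. Averaging~\eqref{f_budget} over $s\in[t/4,t/2]$, we obtain
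\begin{equation}\label{f_D}
L\D(t)\leq C\beta\big(1+y(t/2)\big).
\end{equation}
We integrate the left inequality in~\eqref{f_main} over $[t/2,t]$. The function $F_L$ is bounded, by~\eqref{f_G_bounds} and~\eqref{f_FG}. So the Cauchy--Schwarz inequality gives
$$
y(t)\leq C\left(1+\sqrt{y(t)\D(t)}+\beta^{-1}\sqrt{L\D(t)}+\beta^4\D(t)\right).
$$
We absorb the first square root into the left hand side and use $\beta^4\leq\beta^{-2}L$ and~\eqref{f_D}. The result is
\begin{equation}\label{f_iteration}
y(t)\leq C\big(1+\beta^{-2}L\D(t)\big)\leq C+\frac{C}{\beta}\,y(t/2).
\end{equation}

If $\eps t\geq\beta^{19}$, we iterate~\eqref{f_iteration} until we reach a time $t'$ with $\eps t'<\beta^{18}$. For large $\beta$ this takes at least seven steps, and $y(t')\leq\beta^6$. Hence $y(t)\leq2C+(C/\beta)^7\beta^6$, which is bounded. Together with~\eqref{f_D} this shows that
\begin{equation}\label{f_upper}
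\bar\rho(t)\leq\frac{C}{(\eps t)^{1/3}},\qquad\D(t)\leq\frac{C\beta}{(\eps t)^{1/3}}\qquad\mbox{for }\beta^{20}\leq\eps t\leq\xi^3.
\end{equation}
In particular, (ii) holds.

Next we prove (iii). Again let $L=(\eps t)^{1/3}$, so that $L\leq\xi^{1-\delta}$. By (ii), $\rho(s)\leq C/L$ for some $s\in[t/2,t]$. If $\rho(t)\leq e/L$, there is nothing to prove. Otherwise
$$
\log\frac{\xi\rho(t)}{e}\geq\log\frac{\xi}{L}\geq2\beta\delta,
$$
and~\eqref{f_entropy} gives $\rho(t)\leq\rho(s)/\delta\leq C/(\delta L)$.

It remains to prove (i). Let $\beta^{75}\leq\eps t\leq\xi^3$ and $L=K(\eps t)^{1/3}$, where $K\geq1$ will depend only on $m$. For large $\beta$ we have $\beta^{25}\leq L\leq\xi^{3/2}$. Choose $t_0=2^{-i}t$, with $i$ an integer, such that $\beta^{21}\leq\eps t_0<2\beta^{21}$. Lemma~\ref{lem_initial} and~\eqref{f_G_bounds} yield
\begin{equation}\label{f_start}
G_L(t_0)\leq m^2+C\beta^{-1/2}.
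\end{equation}

Let $t'\in\{2t_0,4t_0,\ldots,t\}$ and $L'=(\eps t')^{1/3}$. Then $\beta^7\leq L'\leq L$ and $\eps L'^2\leq1$. Also $\bar\rho(t')\leq\beta^{-2}$, by~\eqref{f_upper}. We integrate the right inequality in~\eqref{f_main} over $[t'/2,t']$ and use~\eqref{f_upper}:
$$
F_L(t')-F_L(t'/2)\leq C\left(\frac{L'^2}{L^2}+\frac{\eps L'^3}{L}+\frac{L'}{L\sqrt{\beta}}+\frac{\beta^5}{L'}\right)\leq C\left(\frac{L'}{L}+\frac{\beta^5}{L'}\right).
$$
The numbers $L'$ form a geometric sequence between $\beta^7$ and $L/K$. Summing over $t'$, we get $F_L(t)-F_L(t_0)\leq C/K+C\beta^{-2}$. By~\eqref{f_G_bounds},~\eqref{f_FG} and~\eqref{f_start},
$$
1-2L\rho(t)\leq G_L(t)\leq m^2+\frac CK+\frac{C}{\sqrt\beta}.
$$
We choose first $K$ and then $\beta_0$ so large that the last two terms add up to at most $(1-m^2)/2$. Then $\rho(t)\geq(1-m^2)/(4L)$, which is (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_z}]
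Let $c,C$ be the constants of Theorem~\ref{thm_main}, and put $K_0=\max\{c,C\}$. Statement (ii) with $t=\xi^5$ gives a time $s\leq\xi^5$ with $\rho(s)\leq K/\xi$.

If $\beta^{75}\leq\eps t<(c/K)^3\xi^3$, then $\rho(t)>K/\xi$ by (i). If $\eps t\leq\beta^{75}$, we apply Lemma~\ref{lem_initial} with $L=\beta^{79}$. Together with~\eqref{f_G_bounds} it gives $\rho(t)\geq(1-m^2)\beta^{-79}/4>K/\xi$ for large $\beta$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prp_entropy}}\label{s_app}

Consider the dynamics~\eqref{f_rates} on the ring $\Z/N\Z$, started from independent spins with mean $m$. Let $\mu^N_t$, $\rho_N$ and $D_N$ be defined as on $\Z$. Let $W(\sigma)$ be the number of walls, and put
$$
\Phi(t)=\sum_{\sigma}\mu_t^N(\sigma)\big(\log\mu_t^N(\sigma)+2\beta W(\sigma)\big).
$$
The weights $e^{-2\beta W}$ satisfy detailed balance. Write $a_x(\sigma)=w_x(\sigma)\mu_t^N(\sigma)$. Then
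$$
\Phi'=-\frac12\sum_x\sum_{\sigma:\,n_x=1}\big(a_x(\sigma)-a_x(\sigma^x)\big)\log\frac{a_x(\sigma)}{a_x(\sigma^x)}\leq-2ND_N,
$$
because $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$.

Clearly $\Phi\leq2\beta N\rho_N$. A configuration is determined by one spin and the $N$ variables $n_x$, each of which has Shannon entropy at most $\rho_N\log(e/\rho_N)$. Hence $\Phi\geq N\rho_N\log(\xi\rho_N/e)-\log2$. Therefore
\begin{equation}\label{f_ring}
\rho_N(t)\log\frac{\xi\rho_N(t)}{e}+2\int_s^tD_N(r)dr\leq2\beta\rho_N(s)+\frac{\log2}{N}.
\end{equation}

The rates are bounded and local, so at each time the finite-dimensional marginals of $\mu^N_t$ converge to those of $\mu_t$. The Hellinger distance does not increase when one passes to marginals, and on $\{-1,1\}^{\Z}$ it is the supremum of the distances between finite-dimensional marginals. Thus $D(r)\leq\liminf_ND_N(r)$ for every $r$. We let $N\to\infty$ in~\eqref{f_ring} and apply Fatou's lemma. \qed

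\end{document}
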